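# Maximum weight stable sets in even-hole-free graphs in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a maximum weight stable set of an even-hole-free graph can be found in polynomial time. The best previous algorithm was quasi-polynomial. The same method counts the stable sets exactly and gives a polynomial-size extended formulation of the stable set polytope. The algorithm repeatedly makes a vertex adjacent to all of one component of its non-neighbourhood, which creates no new hole. We show that a smallest such component has bounded tree-independence number, although the whole graph need not.

## 1. Introduction

A *hole* is an induced cycle of length at least four. A graph is *even-hole-free* if all its holes have odd length.

Aboulker, Charbit, Trotignon and Vušković [1] studied elimination orderings because the decomposition theorems for classes such as this one are hard to use for optimization. They found a maximum weight clique of an even-hole-free graph in time $O(nm)$. The corresponding problem for stable sets (MWIS) is a long-standing open problem; see [8] for its history.

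**Previous results.** Chudnovsky, Gartland, Hajebi, Lokshtanov and Spirkl [8] gave a quasi-polynomial algorithm for MWIS in even-hole-free graphs and asked for a polynomial one. Polynomial algorithms were known for subclasses, including the even-hole-free graphs that are cap-free [6], pyramid-free [11], or of bounded clique number [7].

The algorithm of [8] uses the *tree-independence number* [13]. This is the least $k$ such that the graph has a tree decomposition in which no bag contains a stable set of size $k+1$. For even-hole-free graphs it is $O(\log^{10}n)$ [8] and can be $\Omega(\log n)$ [16]. As noted in [8], even an optimal bound would therefore leave that algorithm quasi-polynomial.

**New results.** The *stable set polynomial* of $G$ is
$$Z_G(x)=\sum_{S\text{ stable}}\ \prod_{v\in S}x_v .$$
A *circuit* will mean an arithmetic circuit with gates $+$ and $\times$ whose inputs are the variables $x_v$ and the constant $1$.

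**Theorem 1.** *Given an even-hole-free graph $G$, one can construct in polynomial time a circuit that computes $Z_G$.*

**Corollary 2.** *Given an even-hole-free graph, one can in polynomial time:*

1. *find a maximum weight stable set, for arbitrary rational weights;*
2. *count the stable sets;*
3. *construct a linear extended formulation of the stable set polytope, and compute the fractional chromatic number.*

The proof rests on a structural theorem. A *proper 1-wheel* consists of a hole $H$, a vertex $a\in H$ and a vertex $x\notin H$ such that:

- $x$ is adjacent to $a$ but to neither neighbour of $a$ in $H$;
- $x$ has two non-adjacent neighbours in $H\setminus\{a\}$.

These are special cases of the 1-wheels of [1]. Let $\mathcal B$ be the class of even-hole-free graphs that contain no proper 1-wheel.

**Theorem 3.** *The graphs in $\mathcal B$ have bounded tree-independence number.*

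Section 3 derives Theorem 1 and Corollary 2 from Theorem 3. Sections 4–6 prove Theorem 3.

## 2. Preliminaries

We identify vertex sets with the subgraphs they induce, and write $\alpha(X)$ for the largest size of a stable subset of $X$. **All paths are induced.** The interior of a path $P$ is $P^*$, and its subpath from $x$ to $y$ is $P[x,y]$.

Two sets are *anticomplete* if they are disjoint and no edge joins them. They are *complete* if they are disjoint and all edges between them are present. An *atom* is a connected graph that cannot be disconnected by deleting a clique.

A *weighting* is a probability distribution $\mu$ on $V(G)$. A set $X$ is *$\mu$-balanced* if every component of $G\setminus X$ has weight at most $1/2$.

Let $J$ be a hole or a triangle. A vertex outside $J$ is a *cap of $J$ on the edge $e$* if its neighbours in $J$ are exactly the ends of $e$.

Every even-hole-free graph satisfies the following three facts.

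**(F1)** *There is no theta, that is, no two non-adjacent vertices are joined by three paths with pairwise anticomplete interiors.*

Two of the paths would have the same parity. In particular, given three pairwise anticomplete connected sets, two non-adjacent vertices outside them cannot both have neighbours in all three.

**(F2)** *If a vertex outside a hole $J$ has a positive even number of neighbours in $J$, then it is a cap of $J$.*

Otherwise its neighbours cut $J$ into an even number of paths. Each forms a triangle or a hole with the vertex, so each has odd length. Then $J$ is even.

**(F3)** *If $b,b'$ are caps of a hole or triangle $J$ on different edges, then no path from $b$ to $b'$ has its interior anticomplete to $J$.*

Deleting the two edges from $J$ leaves two paths of different parity, possibly of length zero. Each would form a chordless cycle with the path from $b$ to $b'$, and one of these cycles would be even.

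We use four results from the literature.

**Theorem A** (Addario-Berry, Chudnovsky, Havet, Reed and Seymour [4]; da Silva and Vušković [14]). *Let $H$ be a hole in an even-hole-free graph $G$. Let $x\notin H$ have three pairwise non-adjacent neighbours in $H$. Then distinct components of $H\setminus N(x)$ lie in distinct components of $G\setminus N[x]$.*

This is a weak form of the star cutset theorem for proper wheels, as stated in [3, Lemma 5.4] and [8, Section 5]. That theorem separates the interior of any long sector from all other non-neighbours of $x$ in $H$ by a subset of $N[x]$.

**Theorem B** (Chudnovsky and Seymour [9]). *Every non-empty even-hole-free graph has a vertex whose neighbourhood is the union of two cliques.*

**Theorem C** (Chudnovsky, Gartland, Hajebi, Lokshtanov and Spirkl [7, Theorem 1.4]). *There is an integer $d$ such that, for every even-hole-free graph and every weighting $\mu$, there is a set $Y$ of at most $d$ vertices for which $N[Y]$ is $\mu$-balanced.*

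**Theorem D** (Dallard, Fomin, Golovach, Korhonen and Milanič [12]). *Given a graph of tree-independence number at most $k$, one can find in time $2^{O(k^2)}n^{O(k)}$ a tree decomposition whose bags all satisfy $\alpha\le 8k$.*

## 3. The algorithm

As in algorithms based on clique cutsets [17], we record the contribution of a part of the graph in a vertex weight. Here, however, we keep that part and add edges to it.

**Lemma 4.** *Let $D$ be a component of $G\setminus N[z]$. Obtain $G'$ from $G$ by adding all edges from $z$ to $D$. Then every hole of $G'$ is a hole of $G$. Moreover, $Z_G(x)=Z_{G'}(x')$, where*
$$x'_z=x_z\,Z_{G[D]}(x),\qquad x'_v=x_v\quad(v\ne z).$$

*Proof.* Put $R=V(G)\setminus(N_G[z]\cup D)$, which is anticomplete to $D$. In a hole of $G'$ through $z$, both neighbours of $z$ have a neighbour in $R$, so neither belongs to $D$. Thus no hole of $G'$ uses a new edge.

The identity follows from
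$$Z_G=Z_{G\setminus z}+x_zZ_{G[D]}Z_{G[R]},\qquad Z_{G'}=Z_{G\setminus z}+x_zZ_{G[R]}.\qquad\square$$

The next lemma uses an extremal choice of component, in the spirit of [15].

**Lemma 5.** *Let $G$ be even-hole-free and not complete. Among all pairs $(z,D)$ where $D$ is a component of $G\setminus N[z]$, choose one with $|D|$ minimum. Then $G[D]\in\mathcal B$.*

*Proof.* Suppose that $D$ contains a proper 1-wheel with hole $H$ and centre $x$. By Theorem A, at least two components of $G\setminus N[x]$ meet $H$. One of them, say $D'$, does not contain $z$. Since $z\notin N[x]$, it contains no neighbour of $z$ either.

So $D'$ is a connected subset of $G\setminus N[z]$ that meets $D$. Hence $D'\subseteq D\setminus\{x\}$, and $(x,D')$ contradicts the choice of $(z,D)$. $\square$

*Proof of Theorem 1, assuming Theorem 3.* First let the graph belong to $\mathcal B$. Theorems 3 and D give, in polynomial time, a tree decomposition whose bags $B_t$ have bounded $\alpha$. Each bag therefore has polynomially many stable subsets.

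We use the usual dynamic programme (compare [13]). Root the tree. Let $A_t$ be the intersection of $B_t$ with the bag of its parent, with $A_t=\emptyset$ at the root. For stable $I\subseteq A_t$, put
$$M_t(I)=\sum_{\substack{J\subseteq B_t\text{ stable}\\ J\cap A_t=I}}\ \prod_{v\in J\setminus I}x_v\ \prod_{c\text{ child of }t}M_c(J\cap A_c).$$
These equations form a circuit of polynomial size, and $M_{\rm root}(\emptyset)$ is the stable set polynomial.

Now let $G$ be any even-hole-free graph. Keep a gate $g_v$ for each vertex, initially the input $x_v$. While the current graph is not complete, do the following.

1. Choose $(z,D)$ as in Lemma 5.
2. Build a circuit for $Z_{G[D]}$ whose inputs are the gates $g_v$, $v\in D$.
3. Replace $g_z$ by the product of $g_z$ and the output of this circuit.
4. Add all edges from $z$ to $D$.

By Lemma 4, the current graph stays even-hole-free, and its stable set polynomial evaluated at $(g_v)$ always equals the original polynomial. By Lemma 5, step 2 takes polynomial time. Every round adds an edge, so there are at most $\binom n2$ rounds. When the graph is complete, output $1+\sum_v g_v$. $\square$

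*Proof of Corollary 2.* Discard all gates on which the output does not depend.

For (1), first delete the vertices of negative weight. Evaluate the circuit with $(+,\times,1)$ replaced by $(\max,+,0)$ and each $x_v$ replaced by the weight of $v$. Then trace back an optimal set. For (2), evaluate the circuit at $x=\mathbf 1$. In both cases no gate has a larger value than the output, so all numbers have polynomial length.

For (3), write $\mathrm{STAB}(G)$ for the convex hull of the incidence vectors of stable sets. In the notation of Lemma 4,
$$\mathrm{STAB}(G)=\{\,p+q:\ p\in\mathrm{STAB}(G'),\ q\in p_z\cdot\mathrm{STAB}(G[D])\,\}.$$
The right side is convex, and it contains each stable set $S$ of $G$: take $(p,q)=(S,0)$ if $z\notin S$, and $(S\setminus D,S\cap D)$ otherwise. Conversely, write $p$ as a convex combination of stable sets of $G'$. Those containing $z$ have total coefficient $p_z$, and each can be extended in $G$ by any stable subset of $D$.

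The polytope $\mathrm{STAB}(G[D])$ has an extended formulation of polynomial size. Take a probability distribution on the stable subsets of each bag, and require adjacent bags to agree on their intersection. Such distributions glue along the tree to a distribution on stable sets. Multiplying the constant terms of this formulation by $p_z$ expresses the condition on $q$ linearly. So each round adds polynomially many variables and constraints.

Finally, the fractional chromatic number is the reciprocal of $\max\{\lambda:\lambda\mathbf 1\in\mathrm{STAB}(G)\}$. $\square$

## 4. Three paths into an atom

The main structural step is the following.

**Proposition 6.** *Let $G\in\mathcal B$, let $a\in V(G)$, and let $\Omega\subseteq V(G)\setminus N[a]$ induce an atom. Then $G\setminus a$ does not contain three pairwise anticomplete paths from $N(a)$ to $\Omega$.*

We prove two lemmas in a common setting. Let $G\in\mathcal B$, and let $u_1,u_2,u_3$ be distinct, pairwise non-adjacent neighbours of $a$. Let $D$ be a connected set anticomplete to $a$ such that each set
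$$F_i=N(u_i)\cap D$$
is non-empty. The sets $F_i$ are pairwise disjoint, since $G$ has no hole of length four.

The first lemma is in the spirit of the three-in-a-tree theorem [10] and of the pyramid cutsets of [8].

**Lemma 7.** *Suppose that no path in $D$ meets all of $F_1,F_2,F_3$. Let $x_i\in F_i$ for $i=1,2,3$. Then some clique meets every path in $D$ between two of $x_1,x_2,x_3$.*

*Proof.*

**(1)** *No induced tree in $D$ contains $x_1,x_2,x_3$.*

A minimal such tree is not a path, so it is a subdivided claw with leaves $x_1,x_2,x_3$. For $\{i,j,l\}=\{1,2,3\}$, its path from $x_j$ to $x_l$ avoids $F_i$. Hence $F_i$ meets only the branch ending at $x_i$, and does not contain the centre. Follow each branch from the centre to its first vertex in the corresponding $F_i$, and continue through $u_i$ to $a$. This gives a theta, proving (1).

We now define sets $C$, $R$ and $B_3$.

- Suppose there is a connected set $C\subseteq D$ containing $x_3$ such that $x_1,x_2$ lie in one component $R$ of $D\setminus N[C]$. Choose $C$ maximal, and put $B_3=N(R)\cap D$.
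- Otherwise put $C=\emptyset$ and $B_3=\{x_3\}$, and let $R$ be the component of $D\setminus x_3$ containing $x_1$. It also contains $x_2$, because no path in $D$ from $x_1$ to $x_2$ contains $x_3$.

In both cases $B_3=N(R)\cap D$ is non-empty, $x_3\notin R$, and $C$ is anticomplete to $R$. For every $k\in B_3$ there is a path $Q_k$ from $x_3$ to $k$ with $Q_k\setminus k\subseteq C$.

Call a path in $R$ from $x_1$ to $x_2$ a *rung*. By the choice of $C$, every $k\in B_3$ has a neighbour on every rung $P$. In fact $k$ has exactly two neighbours on $P$, and they are adjacent. Otherwise $P\cup Q_k$ would contain a tree forbidden by (1).

**(2)** *On each rung, all vertices of $B_3$ have the same two neighbours.*

Suppose that $k,k'\in B_3$ are adjacent to the ends of different edges $st,s't'$ of a rung $P$. Assume that $x_1,s,t,s',t',x_2$ occur in this order, possibly with $t=s'$. Since $k\ne k'$, we have $x_3\in C$.

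Let $S$ be a path from $k$ to $k'$ with interior in $C$. Then $J=S\cup P[t,s']$ is a hole or a triangle, and
$$P'=P[x_1,s]\cup S\cup P[t',x_2]$$
is a path. In particular $x_3\notin P'$.

Let $Q$ be a shortest path in $C$ from $x_3$ to a vertex $q$ with a neighbour in $S$. Then $Q$ is disjoint from $P'$, and $q$ is its only vertex with neighbours in $P'$. By (1), these neighbours are the two ends of an edge of $S$.

Thus $s,t',q$ are caps of $J$ on three different edges. The paths $P[x_1,s]$, $P[x_2,t']$ and $Q$ are pairwise anticomplete, and only their last vertices have neighbours in $J$. Going round $J$ in either direction, we see that every vertex of $J$ lies on a path from $x_2$ to $x_3$, and on a path from $x_1$ to $x_3$. So $J$ avoids $F_1\cup F_2$.

The connected set $P[x_1,s]\cup\{u_1,a,u_2\}\cup P[t',x_2]$ now contains a path from $s$ to $t'$ whose interior is anticomplete to $J$. This contradicts (F3) and proves (2).

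On each rung, call the two vertices given by (2) *first* and *second*, in order from $x_1$. Let $B_1$ be the set of all first vertices and $B_2$ the set of all second vertices. Both sets are complete to $B_3$.

**(3)** *Let $k\in B_3$. For $i=1,2$, let $P_i$ be a path in $R$ from $x_i$ to a vertex $r_i$ that is the only neighbour of $k$ on $P_i$. Then $r_1,r_2$ are the two neighbours of $k$ on some rung.*

If $P_1,P_2$ were anticomplete, then $P_1\cup P_2\cup Q_k$ would contradict (1). So $P_1\cup P_2$ is connected and contains a rung. The two neighbours of $k$ on that rung must be $r_1,r_2$. This proves (3).

Applying (3) to initial and final segments of rungs shows that $B_1$ is complete to $B_2$. So $B_1,B_2,B_3$ are pairwise complete. Since there is no hole of length four, at least two of them are cliques. The union of these two is a clique.

It remains to show that every path in $D$ between two of $x_1,x_2,x_3$ meets at least two of $B_1,B_2,B_3$. A rung meets $B_1$ and $B_2$. Any other such path starts at $x_1$ or $x_2$ and leaves $R$. Its first vertex $k$ outside $R$ lies in $B_3$. Apply (3) to the part before $k$ and a segment of a rung from the other end. This shows that the vertex before $k$ lies in $B_1\cup B_2$. $\square$

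**Lemma 8.** *Suppose that some path in $D$ meets all of $F_1,F_2,F_3$. Then, after renumbering, there are a clique $K\subseteq F_3$ and two components of $D\setminus F_3$, each meeting $F_1\cup F_2$, that lie in different components of $D\setminus K$.*

*Proof.*

**(1)** *Let $\{i,j,l\}=\{1,2,3\}$. Let $M$ be a path in $D$ whose ends lie in $F_i\cup F_j$ and whose interior avoids $F_i\cup F_j$. Then $M\cap F_l$ is empty or consists of two adjacent vertices.*

Otherwise $u_l$ has exactly one neighbour in $M$, or has two non-adjacent neighbours in $M$. All its neighbours in $M$ lie in $M^*$.

If $M$ has one end in each of $F_i,F_j$, then $M\cup\{u_i,a,u_j\}$ is a hole. Together with $u_l$, it violates (F2) or forms a proper 1-wheel.

If both ends lie in $F_i$, say, then $M\cup\{u_i,a,u_l\}$ contains a theta. One end of the theta is $u_i$. The other is the unique neighbour of $u_l$ in $M$, or $u_l$ itself. This proves (1).

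Take a minimal path in $D$ meeting all three sets. After renumbering, it is the interior of a path $P$ from $u_1$ to $u_2$. By (1), it meets $F_3$ in two adjacent vertices $s,t$, with $s$ nearer to $u_1$.

Put $P_1=P[u_1,s]$ and $P_2=P[t,u_2]$. The interior $P_i^*$ meets $F_i$ and avoids $F_3$. Let $R_i$ be the component of $D\setminus F_3$ containing $P_i^*$.

**(2)** $R_1\ne R_2$.

Suppose otherwise. Let $L=f_1\cdots f_m$ be the interior of a shortest path in $D\setminus F_3$ from $P_1^*$ to $P_2^*$. Then $m\ge1$. In $L$, only $f_1$ has neighbours in $P_1^*$, and only $f_m$ has neighbours in $P_2^*$. We make two observations, each of which has a symmetric version.

*(a) The vertex $s$ has no neighbour in $L\setminus f_1$.*

Otherwise let $i>1$ be largest with $f_i$ adjacent to $s$. Follow $P_1^*$, then $s,f_i,\dots,f_m$, and then $P_2^*$ from the last neighbour of $f_m$ in it. This is a path from $F_1$ to $F_2$ with exactly one vertex in $F_3$. A subpath of it contradicts (1).

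*(b) If $u_1$ has no neighbour in $L\setminus f_1$, then $f_1$ has exactly two neighbours in $P_1$, and they are adjacent.*

Take a path from $u_2$ to $f_1$ inside $L\cup(P_2\setminus t)$. By (a), only its end $f_1$ has neighbours on the path $P_1\cup\{u_3\}$. If (b) fails, the union of these two paths contains an induced subdivided claw with centre in $D$ and leaves $u_1,u_2,u_3$. Adding $a$ gives a theta.

If $m=1$, then (b) and its symmetric version show that $f_1$ has four neighbours in the hole $P\cup\{a\}$, contrary to (F2). So $m\ge2$.

Let $h_1$ be the neighbour of $f_1$ in $P_1$ nearest to $s$. Let $h_2$ be the neighbour of $f_m$ in $P_2$ nearest to $t$. By (a) and its symmetric version,
$$J=L\cup P[h_1,h_2]$$
is a hole in $D$. The vertex $u_3$ is a cap of $J$ on $st$.

Suppose that $J$ avoids $F_1$. By (b), the vertex $h$ preceding $h_1$ on $P_1$ is a cap of $J$ on $h_1f_1$. The path from $h$ along $P_1$ to $u_1$, and then through $a$ to $u_3$, contradicts (F3). So $J$ meets $F_1$, and symmetrically it meets $F_2$.

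Thus $J$ has at least three vertices in $F_2\cup F_3$, and these cut $J$ into paths. Applying (1) to each of these paths shows that $u_1$ has an even number of neighbours in $J$. This number is positive, so $u_1$ is a cap of $J$ by (F2). Now the path $u_1au_3$ contradicts (F3). This proves (2).

By (F1), the components $R_1,R_2$ cannot both meet both $F_1$ and $F_2$. By symmetry, assume that $R_1$ avoids $F_2$. Define:

- $A_1$, the union of the components of $D\setminus F_3$ that meet $F_1$ but not $F_2$;
- $A_2$, the union of the components of $D\setminus F_3$ that meet $F_2$;
- $B_i=N(A_i)\cap D$ for $i=1,2$.

Then $R_i\subseteq A_i$, $B_i\subseteq F_3$, and $F_1\cup F_2\subseteq A_1\cup A_2$. A *link* is an edge between $B_1$ and $B_2$.

**(3)** *The sets $B_1,B_2$ are disjoint, and every path in $D$ from $A_1$ to $A_2$ contains a link.*

Let $M$ be an inclusion-minimal path in $D$ from $B_1$ to $B_2$, possibly a single vertex. Only its first vertex is in $B_1$, and only its last is in $B_2$. Hence it avoids $A_1\cup A_2$.

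Extend its ends by shortest paths through $A_1$ and $A_2$, respectively, to $F_1\cup F_2$. The result is a path to which (1) applies. Since the ends of $M$ lie in $F_3$, it follows that $M$ is a single edge. This proves (3).

**(4)** *There are no disjoint links $bc,b'c'$, with $b,b'\in B_1$, such that $bc'$ and $b'c$ are both non-edges.*

Suppose there are. Let $S$ be a path from $b$ to $b'$ with interior in $A_1\cup\{u_1\}$. Let $T$ be a path from $c$ to $c'$ with interior in $A_2\cup\{u_2\}$. Each forms a triangle or a hole with $u_3$, so both have odd length.

If $u_1\in S$, then $a$ has exactly two neighbours in the hole $S\cup\{u_3\}$, and they are non-adjacent. This contradicts (F2). So $S^*\subseteq A_1$, and the only edges between $S$ and $T$ are the two links. Then $S\cup T$ is an even hole, proving (4).

By (4), the neighbourhoods in the bipartite graph of links are nested. Order $B_1=\{b_1,b_2,\dots\}$ and $B_2=\{c_1,c_2,\dots\}$ by decreasing neighbourhood in that graph. If $b_ic_j$ is a link, then so is $b_{i'}c_{j'}$ for all $i'\le i$ and $j'\le j$.

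Choose $i,j$ largest such that $\{b_1,\dots,b_i\}$ and $\{c_1,\dots,c_j\}$ are cliques. There is no link $b_{i+1}c_{j+1}$, since two non-cliques complete to each other contain a hole of length four. Hence
$$K=\{b_1,\dots,b_i,c_1,\dots,c_j\}$$
meets every link.

Decrease $i$ and $j$ as long as $K$ still meets every link. If both remain positive, minimality shows that $b_ic_{j+1}$ is a link, and hence so is $b_ic_j$. In every case $K$ is a clique. By (3), it separates $R_1$ from $R_2$ in $D$. $\square$

*Proof of Proposition 6.* Suppose that three such paths exist. Shorten them so that the first vertex $u_i$ of the $i$th path is its only vertex in $N(a)$. Let $T_i$ be the rest of that path, and let $x_i$ be the first vertex of $T_i$.

Put $D=\Omega\cup T_1\cup T_2\cup T_3$. Then $x_i\in F_i\subseteq\Omega\cup\{x_i\}$, and $T_i$ avoids $F_j$ for $j\ne i$.

Suppose that Lemma 7 applies. Its clique $K$ meets at most one of the anticomplete sets $T_i$. The other two meet $\Omega$ and lie in different components of $D\setminus K$.

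Otherwise Lemma 8 applies. Every component of $D\setminus F_3$ that meets $F_1\cup F_2$ also meets $\Omega$, because $T_1$ and $T_2$ avoid $F_3$.

In both cases a clique $K$ separates two vertices of $\Omega\setminus K$ in $D$. Then $K\cap\Omega$ disconnects $\Omega$, a contradiction. $\square$

## 5. Separating two vertices

We convert Proposition 6 into a statement about separators by using a covering lemma. Its averaging argument is similar to one in [5].

**Lemma 9.** *Let $G_1,\dots,G_r$ be even-hole-free graphs on the same finite set $E$. Suppose that no set of $\ell$ elements is stable in all of them. Then $E=E_1\cup\dots\cup E_r$ with $\alpha(G_i[E_i])\le4r^2\ell$ for each $i$.*

*Proof.* Maximize $y(E)$ over all $y\ge0$ such that $y(K)\le1$ for every clique $K$ of every $G_i$. Let $y$ be optimal, with value $\nu$.

Let $A$ be a non-empty subset of the support of $y$. By Theorem B, for each $i$ we can order $A$ so that each element, together with its earlier neighbours in $G_i$, is covered by two cliques. Therefore
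$$\sum_{e\in A}y_e\;y(N_{G_i}[e]\cap A)\le4\,y(A).$$
Summing over $i$, we find $e\in A$ whose $r$ closed neighbourhoods have total weight at most $4r$ in $A$.

Start with the whole support. Repeatedly select such an element and delete its closed neighbourhoods. This selects at least $\nu/(4r)$ elements, and they form a stable set in every $G_i$. So $\nu\le4r\ell$.

By linear programming duality, the cliques of the graphs $G_i$ can be given non-negative weights of total $\nu$ so that every element is covered with weight at least $1$. Let $E_i$ consist of the elements covered with weight at least $1/r$ by cliques of $G_i$. A stable set meets each clique at most once, so $\alpha(G_i[E_i])\le r\nu$. $\square$

Given a map $f:E\to V(G)$, let $G^f$ be the graph on $E$ in which two elements are adjacent when their images are equal or adjacent. It arises from an induced subgraph of $G$ by replacing vertices with cliques. So it is even-hole-free whenever $G$ is.

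Call a relation on $\{1,\dots,\ell\}$ *sparse* if there are no $i\ne i'$ and $j\ne j'$ such that both $i,i'$ are related to both $j,j'$. By the Kővári–Sós–Turán bound, a sparse relation has $O(\ell^{3/2})$ pairs. By considering a random triple, we can fix an absolute constant $\ell$ with the following property.

**(S)** *For any three sparse relations on $\{1,\dots,\ell\}$, there are three indices such that no two distinct ones are related, in either order, by any of the relations.*

**Lemma 10.** *Let $G\in\mathcal B$, let $a\in V(G)$, and let $\Omega\subseteq W\subseteq V(G)\setminus N[a]$. Suppose that $\Omega$ is an atom, and that the neighbours in $\Omega$ of each component of $W\setminus\Omega$ form a clique. Then some $X\subseteq N(a)\cup\Omega$ with $\alpha(X)\le32\ell$ meets every path from $N(a)$ to $\Omega$ whose interior lies in $W\setminus\Omega$.*

*Proof.* Let $E$ be the set of these paths. Let $f$ and $g$ map each path to its end in $N(a)$ and in $\Omega$, respectively.

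Suppose that $P_1,\dots,P_\ell$ form a stable set in both $G^f$ and $G^g$. Put $u_i=f(P_i)$ and $T_i=P_i\setminus u_i$. If $P_i^*$ is non-empty, then the component of $W\setminus\Omega$ containing it has $g(P_i)$ as a neighbour. It therefore has no other $g(P_j)$ as a neighbour. It follows that the sets $T_i$ are pairwise anticomplete.

The relation "$u_i$ has a neighbour in $T_j$" is sparse, by (F1) applied to $\{a\},T_j,T_{j'}$. By (S), three of the paths are pairwise anticomplete. This contradicts Proposition 6.

So Lemma 9 applies to $G^f$ and $G^g$. Take $X=f(E_1)\cup g(E_2)$. $\square$

**Proposition 11.** *There is a constant $c\ge1$ such that any two non-adjacent vertices $a,b$ of a graph $G\in\mathcal B$ are separated by a set $X\subseteq V(G)\setminus\{a,b\}$ with $\alpha(X)\le c$.*

*Proof.* Put $W=V(G)\setminus(N[a]\cup N[b])$. Repeatedly splitting $W$ along clique cutsets gives a tree decomposition whose bags are atoms and in which adjacent bags intersect in cliques, possibly empty [17]. Each bag $\Omega$ satisfies the hypotheses of Lemma 10. Let $X_\Omega$ be the set that the lemma provides.

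Let $E$ be the set of paths from $a$ to $b$ of length at least three. Each $P\in E$ consists of $a$, a vertex $f(P)\in N(a)$, a possibly empty path $T(P)\subseteq W$, a vertex $g(P)\in N(b)$, and $b$.

Put $G_1=G^f$ and $G_2=G^g$. Let two paths $P,P'$ be adjacent in $G_3$ when some bag meets both $T(P)$ and $T(P')$. The bags meeting a non-empty $T(P)$ form a subtree. So $G_3$ is chordal, and in particular even-hole-free.

Suppose that $P_1,\dots,P_\ell$ form a stable set in all three graphs. Then the sets $T(P_i)$ are pairwise anticomplete. Consider three relations between $i$ and $j$:

- $f(P_i)$ has a neighbour in $T(P_j)$;
- $g(P_i)$ has a neighbour in $T(P_j)$;
- $f(P_i)$ is adjacent to $g(P_j)$.

The first two are sparse by (F1). The third is sparse because there is no hole of length four. By (S), three of the paths have pairwise anticomplete interiors, contrary to (F1).

Lemma 9 therefore gives $E=E_1\cup E_2\cup E_3$ with $\alpha(G_i[E_i])\le36\ell$. For subtrees of a tree, the minimum number of nodes meeting all of them equals the maximum number of pairwise disjoint ones. So there is a family $\mathcal O$ of at most $36\ell$ bags such that every non-empty $T(P)$ with $P\in E_3$ meets a bag in $\mathcal O$. Also, at most $36\ell$ paths in $E_3$ have $T(P)=\emptyset$, since these are isolated in $G_3$.

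Let $X$ be the union of:

- the clique $N(a)\cap N(b)$;
- the sets $f(E_1)$ and $g(E_2)$;
- the vertices $f(P)$ with $P\in E_3$ and $T(P)=\emptyset$;
- the sets $X_\Omega$ with $\Omega\in\mathcal O$.

If $T(P)$ meets $\Omega$, then $X_\Omega$ meets the part of $P$ from $f(P)$ to its first vertex in $\Omega$. Hence $X$ meets every path from $a$ to $b$. It contains neither $a$ nor $b$, and
$$\alpha(X)\le1+108\ell+1152\ell^2.\qquad\square$$

## 6. Proof of Theorem 3

Following the strategy of [7, 8], we combine the separation of pairs with Theorem C. Let $G\in\mathcal B$, assume $d\ge1$, and put $k=cd+1$.

**Step 1.** *For every weighting $\mu$, there is a $\mu$-balanced set $X$ with $\alpha(X)\le k$.*

Suppose not. Then for every $X$ with $\alpha(X)\le k$, there is a unique component $B(X)$ of $G\setminus X$ with weight greater than $1/2$.

Call a vertex $v$ *separable* if there is a set $X_v$ with $\alpha(X_v)\le c$ and $N[v]\cap B(X_v)=\emptyset$. Given two non-adjacent vertices, separate them by a set $X$ as in Proposition 11. One of them lies in a component other than $B(X)$, so it is separable. Thus the non-separable vertices form a clique $K$.

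Since $K$ is not balanced, $G\setminus K$ has positive weight. Apply Theorem C to $G\setminus K$, with $\mu$ rescaled. We obtain a set $Y$ of at most $d$ separable vertices such that every component of $G\setminus(K\cup N[Y])$ has $\mu$-weight at most $1/2$.

Put $X=K\cup\bigcup_{v\in Y}X_v$. Then $\alpha(X)\le k$, and $B(X)\subseteq B(X_v)$ for each $v\in Y$. So $B(X)$ is a connected set of weight greater than $1/2$ that avoids $K\cup N[Y]$. This is a contradiction.

**Step 2.** *The tree-independence number of $G$ is at most $5k+2$.*

This step is standard (compare [2, 12]). We prove the following by induction on $|C|$. If $C$ is connected and $\alpha(N(C))\le4k+1$, then $N[C]$ has a tree decomposition in which some bag contains $N(C)$ and every bag satisfies $\alpha\le5k+2$.

Choose $v\in C$, put $S=N(C)\cup\{v\}$, and let $I$ be a maximum stable subset of $S$. Then $|I|\le4k+2$. Apply Step 1 to the uniform distribution on $I$, obtaining a set $X$.

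Let $A$ be a component of $G\setminus X$. Any stable subset of $S\cap A$ can be extended by $I\setminus(A\cup X)$. Since $I$ is maximum,
$$\alpha(S\cap A)\le|I\cap A|+|I\cap X|\le3k+1.$$

Each component $C'$ of $C\setminus(X\cup\{v\})$ lies in some such $A$, and $N(C')\subseteq X\cup(S\cap A)$. Hence $\alpha(N(C'))\le4k+1$, and the induction hypothesis applies to $C'$.

Join the resulting decompositions, at the bags containing $N(C')$, to a new bag $S\cup(X\cap C)$. This bag contains every $N(C')$ and satisfies $\alpha\le5k+2$. This completes the induction.

Applying the statement to the components of $G$ proves Theorem 3, and with it Theorem 1 and Corollary 2. $\square$

## 7. Remarks

The exponent in the running time is a large absolute constant, which we have not tried to optimize. The argument does not determine the complexity of the ordinary chromatic number of even-hole-free graphs.
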